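\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=26mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\floor}[1]{\lfloor #1\rfloor}

\title{The Lifshitz law for finite-range majority dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study majority dynamics with fair tie-breaking on $\Z^d$, for an arbitrary finite symmetric system of weighted neighbours, under synchronous updates or independent Poisson clocks. In the plane we prove the Lifshitz law for every such rule: the extinction time of a filled $N\times N$ square is of order $N^2$, with high probability and in all moments. This includes the synchronous triangular lattice, a case left open by Yang and Zhong. In every dimension $d\ge2$ and for every rule, we prove that a filled cube survives for a time at least $cN^2$. For the nearest-neighbour zero-temperature Ising model, this removes the logarithm from the lower bound of Caputo, Martinelli, Simenhaus and Toninelli in dimension three, and it replaces a linear lower bound in higher dimensions. The proofs use no exact solution. The upper bound comes from a Dirichlet eigenvalue estimate, and the lower bound from a barrier that is flat in the directions of the interaction. We also deduce that every synchronous rule erases sparse independent errors, which answers a question of Fat\`es, Marcovici and Taati.
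\end{abstract}

\section{Introduction and main results}\label{sec:intro}

An interface whose speed is proportional to its curvature erases a droplet of diameter $N$ in a time of order $N^2$. This prediction of Lifshitz~\cite{lif} should depend neither on the range of the interaction nor on the order in which sites are updated. Its proofs at zero temperature, however, rest on two special features of the nearest-neighbour model: the interface is a simple exclusion process in dimension two, and a lozenge tiling in dimension three. These descriptions are in general lost when the neighbourhood is changed, or when a non-bipartite lattice is updated in parallel.

Let $d\ge2$. A \emph{rule} is a function $J:\Z^d\to[0,\infty)$ with $J(0)=0$ and $J(-v)=J(v)$, whose support is finite and spans $\R^d$. When a site $x$ is updated in a configuration $\eta\in\{0,1\}^{\Z^d}$, we compare
\[
  \sum_v J(v)\,\eta(x+v)\qquad\text{with}\qquad \frac12\sum_v J(v).
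\]
The new state of $x$ is $1$ if the first quantity is larger, $0$ if it is smaller, and a fresh fair coin if the two are equal. In the \emph{synchronous} schedule, all sites are updated together at each positive integer time. In the \emph{Poisson} schedule, each site is updated at the rings of its own rate-one clock; this is the zero-temperature heat-bath dynamics of the Ising model with couplings $J$. For either schedule, let $T_N$ be the first time at which no ones remain, starting with ones exactly on $Q_N=\{0,\ldots,N-1\}^d$. By monotonicity, $T_N$ stochastically dominates the recovery time of every perturbation that fits in a translate of $Q_N$.

For the nearest-neighbour rule with Poisson clocks, Fontes, Schonmann and Sidoravicius~\cite{fss} proved $T_N=O(N^d)$. Caputo, Martinelli, Simenhaus and Toninelli~\cite{cmst} showed that $T_N$ is of order $N^2$ for $d=2$, where the scaling limit is also known~\cite{lst}. For $d=3$ they placed $T_N$ between $cN^2/\log N$ and $N^2(\log N)^C$, and asked how to remove the logarithms. Lacoin~\cite{lac} extended the upper bound to $d\ge4$. There the available lower bound was $cN$, and he asked for any improvement~\cite[Remark~2.3]{lac}. Blanquicett~\cite{bla} obtained polynomial upper bounds for a class of planar voter-type rules with more general neighbourhoods. In the synchronous setting, Yang and Zhong~\cite{yz} recently proved that $T_N$ is of order $N^2$ on the square lattice, as conjectured by Fat\`es, Marcovici and Taati~\cite{fmt}. They transfer the result of~\cite{cmst} using the two-colouring of $\Z^2$, and they leave open the non-bipartite case, in particular the triangular lattice~\cite[Section~5]{yz}.

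Our first theorem shows that the planar Lifshitz law is universal among these rules.

\begin{theorem}[The Lifshitz law in the plane]\label{thm:plane}
Let $d=2$. For every rule and either schedule, there are constants $0<A<B<\infty$ and $c>0$ such that, for all large $N$,
\[
  \PP(T_N\le AN^2)\le e^{-cN^{1/3}},\qquad \PP(T_N>BN^2)\le e^{-cN}.
\]
Moreover, $\EE T_N^r=\Theta(N^{2r})$ for every fixed $r>0$.
\end{theorem}

The triangular lattice is the rule equal to $1$ on $\pm(1,0)$, $\pm(0,1)$ and $\pm(1,1)$. The second theorem gives the lower half of the Lifshitz law, with no logarithmic loss, in all dimensions.

\begin{theorem}[Diffusive lower bound in every dimension]\label{thm:all}
Let $d\ge2$. For every rule and either schedule, there are constants $A,B,c>0$ such that, for all large $N$,
\[
  \PP(T_N\le AN^2)\le e^{-cN^{1/3}},\qquad \PP(T_N>BN^d)\le e^{-cN}.
\]
\end{theorem}

For the nearest-neighbour rule, the lower bound matches the upper bounds of~\cite{cmst,lac} up to their logarithmic factors. We do not prove a matching upper bound when $d\ge3$. The bound $BN^d$ is nevertheless enough to treat infinitely many errors. Fat\`es, Marcovici and Taati asked, as a special case of~\cite[Question~7.5]{fmt}, whether the synchronous four-neighbour rule recovers from a sparse random perturbation.

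\begin{corollary}[Recovery from random errors]\label{cor:random}
For every $d\ge2$ and every rule there is $\varepsilon_0>0$ with the following property. If the initial states are independent and equal to $1$ with probability $\varepsilon\le\varepsilon_0$, then under the synchronous schedule every site is almost surely eventually $0$.
\end{corollary}

Several tools come from earlier work. The comparison of schedules in Section~\ref{sec:red} is that of Yang and Zhong~\cite[Section~2]{yz}, applied to a double cover of the lattice; it relies on the censoring inequality of Peres and Winkler~\cite{pw}. Killed energy-conserving chains appear in the spectral gap estimate of~\cite{cmst}, and shrinking deterministic barriers are used for upper bounds in~\cite{cmst,lac}. We also use comparison of Dirichlet forms along paths~\cite{dsc} and the Carne--Varopoulos bound~\cite{car,var}, in the form due to Davies~\cite{dav}. The passage from dimension two to the bound $N^d$, and the multiscale scheme behind Corollary~\ref{cor:random}, follow~\cite{fss}. The new ingredients are an eigenvalue bound for the interface of an arbitrary planar rule, and a barrier near which the irreversible flips can be controlled without a logarithmic cost.

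\paragraph{Overview of the proof.}
Section~\ref{sec:red} reduces both schedules to Poisson clocks, and identifies a class of configurations on which the dynamics is a symmetric Markov chain. Section~\ref{sec:upper} proves the upper bound. A corner that has not been eroded deeply admits many more ways to insert a column than to remove one, and this forces the chain to leave such states quickly. Section~\ref{sec:lower} proves the lower bound by showing that the droplet keeps containing a slowly shrinking sublevel set of a cubic function. Section~\ref{sec:conseq} completes the proofs.

\section{Reduction to continuous time}\label{sec:red}

Throughout, $c$ and $C$ denote positive constants that depend only on $J$ and may change from line to line, and $N$ is large. Distances are measured in the supremum norm.

\subsection{The double cover and invariant regions}

Choose one vector from each pair $\pm v$ in the support of $J$, and call these vectors $v_1,\ldots,v_n$. We work on one of two groups:
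\[
  \Gamma=\Z^d\ \text{ with }\ g_i=v_i,\qquad\text{or}\qquad
  \Gamma=\Z^d\times(\Z/2\Z)\ \text{ with }\ g_i=(v_i,1).
\]
In both cases the neighbours of $x\in\Gamma$ are the sites $x\pm g_i$, with weight $J(v_i)$, and $\bar x$ denotes the projection of $x$ to $\Z^d$. The second graph is the bipartite double cover of the first. We may \emph{reorient} a generator, replacing $(g_i,v_i)$ by $(-g_i,-v_i)$, without changing the dynamics.

Processes driven by the same clocks and coins preserve the pointwise order. In particular, freezing sites at $1$ gives an upper bound for the process, and freezing sites at $0$ gives a lower bound.

Let $u$ be a linear form that vanishes on some $v_i$. If all ones lie in an open or closed half-space bounded by a level set of $u$, they remain there forever. Indeed, a site outside the half-space has both neighbours $x\pm g_i$ outside it, and at least one neighbour from every other pair, so it sees a strict majority of zeros. We call such a region \emph{invariant}. Every facet of the zonotope $Z=\sum_i[-1,1]v_i$ is parallel to some $v_i$. Hence the finite sets
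\[
  \Lambda_\rho=\{x\in\Gamma:\bar x\in\rho Z\}
\]
are invariant, and so are the sets defined in the same way by translates of $\rho Z$. Let $S_N$ be the extinction time of the Poisson dynamics on $\Gamma$, started with ones exactly on $\Lambda_N$. Sections~\ref{sec:upper} and~\ref{sec:lower} prove the following.

\begin{proposition}\label{prop:main}
For either choice of $\Gamma$,
\[
  \PP(S_N>CN^d)\le e^{-cN},\qquad \PP(S_N\le cN^2)\le e^{-cN^{1/3}}.
\]
\end{proposition}

\subsection{Scans and clocks}

Let $\widehat T_N$ be the extinction time of the synchronous process on $\Z^d$ started from $NZ\cap\Z^d$. The next lemma adapts~\cite[Lemmas~2.2--2.4 and Remark~2.5]{yz}. We include the short proof.

\begin{lemma}[Comparison of schedules]\label{lem:compare}
Let $\Gamma$ be the double cover. There is an integer $\kappa=\kappa(J)$ such that, for all integers $k\ge1$,
\begin{align*}
  \PP(\widehat T_N\ge\kappa k)&\le\PP(S_N>k)+|\Lambda_N|e^{-k},\\
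  \PP(S_N>\kappa k)&\le\PP(\widehat T_N\ge k)+|\Lambda_N|e^{-k}.
\end{align*}
\end{lemma}

\begin{proof}
The $j$th \emph{scan} updates all sites of $\Lambda_N$ in the layer $\Z^d\times\{j\bmod2\}$. These sites are pairwise nonadjacent. Start with ones on $\Lambda_N$. By induction, after $k$ scans the two layers are distributed as rounds $k$ and $k-1$ of the synchronous process. Thus $\PP(\widehat T_N\ge k)$ is the probability that some one survives $k$ scans.

The censoring inequality~\cite[Theorem~1.1]{pw} applies to a ferromagnetic Ising model on a finite set with fixed boundary spins, started from its maximal configuration. It states that deleting terms from a deterministic sequence of heat-bath updates makes the outcome stochastically larger. Letting the temperature tend to zero gives the same statement for majority updates on $\Lambda_N$. We apply it conditionally on the ring times.

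Say that two updates \emph{conflict} if their sites are equal or adjacent. Reordering a sequence of updates does not change the law of its outcome, provided that conflicting updates keep their order. A \emph{chain} is a sequence of rings at increasing times in which consecutive rings conflict. The expected number of chains of length $q$ in $\Lambda_N\times[0,k]$ is at most
\begin{equation}\label{eq:chains}
  |\Lambda_N|(2n+1)^q\,k^q/q!.
\end{equation}
For $q=\kappa k/2$ with $\kappa$ large and even, this is at most $|\Lambda_N|e^{-k}$. Suppose there is no such chain. If the longest chain ending at a given ring has length $r$, assign that ring to scan $2r-1$ or $2r$, according to its layer. This turns the rings in $[0,k]$ into a subsequence of $\kappa k$ scans and keeps conflicting updates in order. Censoring gives the first inequality.

For the second, let $D_0(x)=0$. Let $D_{j+1}(x)$ be the first ring at $x$ after all the times $D_j(y)$, where $y\in\Lambda_N$ is equal or adjacent to $x$. Then $D_k(x)$ is a maximum of at most $(2n+1)^k$ variables, each a sum of $k$ independent mean-one exponentials. Therefore
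\[
  \PP\bigl(\max_xD_k(x)>\kappa k\bigr)\le|\Lambda_N|(2n+1)^k2^ke^{-\kappa k/2}\le|\Lambda_N|e^{-k}
\]
for large $\kappa$. Outside this event, keep only the rings $D_j(x)$ with $1\le j\le k$ and $x$ in the layer of scan $j$. They occur by time $\kappa k$, and conflicting ones occur in the order of their scans. They are thus equivalent to $k$ complete scans, and censoring applies again.
\end{proof}

\subsection{Ordered configurations}

Fix an orientation of the generators and a finite set $W\subset\Gamma$. A configuration $\eta$ is \emph{ordered on $W$} if
\[
  \eta(x-g_i)\ge\eta(x)\ge\eta(x+g_i)\qquad(x\in W,\ 1\le i\le n).
\]

\begin{lemma}[Symmetric dynamics]\label{lem:ordered}
Freeze all sites outside $W$, and start the Poisson dynamics from a configuration ordered on $W$. Then the configuration stays ordered on $W$. A site $x\in W$ flips at rate $1/2$ if all $x-g_i$ are ones and all $x+g_i$ are zeros, and it cannot flip otherwise. In particular, the jump rates are symmetric.
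\end{lemma}

\begin{proof}
If $\eta(x)=1$, then all $x-g_i$ are ones. So the ones carry at least half of the weight at $x$, with equality exactly when all $x+g_i$ are zeros. The case $\eta(x)=0$ is analogous. A flip at such a tie preserves all the inequalities and leaves the tie in place.
\end{proof}

\section{The upper bound}\label{sec:upper}

\subsection{Erosion of a planar corner}

Fix a plane $\Pi$ spanned by two of the vectors $v_i$, and let $\Gamma'$ be the subgroup generated by those $g_i$ with $v_i\in\Pi$. The \emph{planar dynamics} is the Poisson majority dynamics on $\Gamma'$ that uses only these neighbours. In this subsection, the index $i$ ranges over them.

\begin{proposition}\label{prop:planar}
Under the planar dynamics, any set of ones of diameter at most $N$ is extinct by time $CN^2$ with probability at least $1-e^{-cN}$.
\end{proposition}

We first reduce this to an exit problem. Orient the generators so that all $v_i$ lie in an open half-plane of $\Pi$. Let $\alpha$ and $\beta$ be generators that project onto the two boundary rays of the cone spanned by the $v_i$. Use linear coordinates $(p,q)$ on $\Pi$ in which $\alpha$ and $\beta$ project to $(1,0)$ and $(0,1)$. Every generator then has $p,q\ge0$.

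The subgroup $\Z\alpha+\Z\beta$ has some finite index $m$ in $\Gamma'$. Since the quotient is finite, each coset contains a sum of generators (with repetitions, but no negative signs). Adding multiples of $\alpha$ and $\beta$ shows that there is an integer $c_0$ such that
\begin{equation}\label{eq:conductor}
  \text{every $x\in\Gamma'$ with $p(x),q(x)\ge c_0$ is a sum of generators.}
\end{equation}

After a translation, the initial ones lie in a parallelogram $\{0\le p,q<k_0\}$, where $k_0$ is an integer of order $N$. This parallelogram is invariant, because its sides are parallel to generators. Put
\[
  k=k_0+c_0,\qquad \ell=16m(k+1),\qquad W=\{0\le p,q<2\ell\}.
\]
We bound the process from above as follows. Sites outside the quadrant $\{p,q\ge0\}$ are frozen at $0$, sites of the quadrant outside $W$ are frozen at $1$, and $W$ is initially filled with ones.

Call $D\subset\Gamma'$ a \emph{down-set} if $x\in D$ implies $x-g_i\in D$ for all $i$. Let $\Omega$ be the family of down-sets consisting of the complement of the quadrant together with a subset of $W$. By Lemma~\ref{lem:ordered}, applied with all generators reoriented, the set of zeros is a Markov chain on $\Omega$. It adds or removes a site at rate $1/2$ whenever the result belongs to $\Omega$. In each of the $m$ cosets, $D\cap W$ is a Young diagram in a $2\ell\times2\ell$ box, so $|\Omega|\le16^{m\ell}$. Define
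\[
  \cH=\{D\in\Omega:\ D\text{ contains no site with }p\ge k\text{ and }q\ge k\}.
\]
By~\eqref{eq:conductor}, every $D\in\Omega\setminus\cH$ contains the parallelogram $\{0\le p,q<k_0\}$. The original process is therefore extinct once the chain has left $\cH$.

\begin{lemma}[Dirichlet eigenvalue]\label{lem:eigen}
Every function $f:\Omega\to\R$ that vanishes outside $\cH$ satisfies
\[
  \sum_{D}f(D)^2\le C\ell\sum_{\{D,D'\}}\bigl(f(D)-f(D')\bigr)^2,
\]
where the last sum is over pairs in $\Omega$ that differ at one site.
\end{lemma}

\begin{proof}
A \emph{row} is a coset of $\Z\alpha$ on which $q\ge0$. There are exactly $m$ rows with $q$ in each interval $[r,r+1)$, $r\ge0$. The \emph{end} of a row in $D$ is the $p$-coordinate of its first site outside $D$. If $D\in\cH$, every row with $q\ge k$ has its end below $k+1$.

\smallskip
\noindent\emph{Step 1: Inserting a column.}
For $j,y\in\{\ell+1,\ldots,2\ell\}$, set
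\[
  D^{j,y}=D\cup\bigl((D+\alpha)\cap\{q<j,\ p<y\}\bigr).
\]
Unions and intersections of down-sets are down-sets, so $D^{j,y}\in\Omega$. The operation adds one site to each row that has $q<j$ and end below $y$, and does nothing else.

Call $y$ \emph{free} for $D$ if no row has its end in $[y,y+1)$. Draw an arrow, labelled $(j,y)$, from $D$ to $D^{j,y}$ whenever $D\in\cH$ and $y$ is free for $D$. The source of an arrow is determined by its target and its label: remove the last site from each row that has $q<j$ and end below $y+1$.

\smallskip
\noindent\emph{Step 2: Degrees.}
For $D\in\cH$, only the $mk$ rows with $q<k$ can prevent a value of $y$ from being free. So at least $\ell(\ell-mk)\ge\ell^2/2$ arrows leave $D$.

To count the arrows entering a given $D'$, let $e_r(D')$ be the end of the row $r\beta+\Z\alpha$. This is a nonincreasing sequence of integers. Suppose $D'=D^{j,y}$ with $D\in\cH$. For $r\ge\ell$ we have $e_r(D)\le k<y$. Hence $e_r(D')=e_r(D)+1$ for $\ell\le r<j$, and $e_r(D')=e_r(D)$ for $r\ge j$. In particular $e_{j-1}(D')>e_j(D')$. The sequence $e_\ell(D'),\ldots,e_{2\ell}(D')$ takes values in $[0,k+1]$, so it has at most $k+1$ strict descents. At most $(k+1)\ell\le\ell^2/16$ arrows therefore enter $D'$. Using $(a-b)^2\ge a^2/2-b^2$, we get
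\begin{equation}\label{eq:arrows}
  \sum_{D\to D'}\bigl(f(D)-f(D')\bigr)^2
  \ge\Bigl(\frac{\ell^2}{4}-\frac{\ell^2}{16}\Bigr)\sum_Df(D)^2,
\end{equation}
where the left sum is over labelled arrows.

\smallskip
\noindent\emph{Step 3: Paths.}
Realise each arrow by adding its sites one at a time, in increasing order of $q$, and in increasing order of $p$ when the values of $q$ agree. A site $x-g_i$ precedes $x$ in this order, so all intermediate sets belong to $\Omega$. The path has at most $2m\ell$ steps.

Fix a label $(j,y)$ and a step that adds a site $x$ to a given set. On any path with this label that uses this step, the rows with $q<q(x)$ have already been treated and the rows with $q>q(x)$ have not. At most $m$ rows have $q=q(x)$. By Step~1, there are at most $2^m$ possibilities for the source. Each step is thus used by at most $2^m\ell^2$ paths. By the Cauchy--Schwarz inequality, the left side of~\eqref{eq:arrows} is at most
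\[
  2m\ell\cdot2^m\ell^2\sum_{\{D,D'\}}\bigl(f(D)-f(D')\bigr)^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:planar}]
The generator of the chain killed on leaving $\cH$ is a symmetric matrix. By Lemma~\ref{lem:eigen}, its eigenvalues are at most $-c/\ell$. The probability of remaining in $\cH$ up to time $t$ is therefore at most
\[
  |\Omega|^{1/2}e^{-ct/\ell}\le4^{m\ell}e^{-ct/\ell}.
\]
For $t=C\ell^2$ with $C$ large, this is at most $e^{-\ell}$.
\end{proof}

\subsection{Slicing}

\begin{proof}[Proof of the first inequality in Proposition~\ref{prop:main}]
Choose a linear form $\psi$ on $\R^d$ that vanishes on $\Pi$ and is nonzero on every $v_i\notin\Pi$. For $d=2$ this means $\psi=0$. The set $\Lambda_N$ meets $O(N^{d-2})$ cosets of $\Gamma'$, and $\psi$ is constant on each of them.

Suppose that all ones lie in the invariant region $\{\psi\ge a\}$. Freezing the sites with $\psi>a$ at $1$ gives an upper bound. For a site with $\psi=a$, each pair of neighbours $x\pm g_i$ with $v_i\notin\Pi$ then consists of a one and a zero, and does not affect the vote. So each coset at level $a$ follows the planar dynamics. By Proposition~\ref{prop:planar}, it is empty after a time $CN^2$ with probability at least $1-e^{-cN}$. Once the level is empty, all ones lie in the invariant region $\{\psi>a\}$. We treat the $O(N^{d-2})$ levels in increasing order and take a union bound over the cosets.
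\end{proof}

\section{The lower bound}\label{sec:lower}

We return to the full set of generators. For $x\in\Gamma$, let
\[
  F(x)=\min\Bigl\{\sum_{i=1}^n|s_i|^3:\ s\in\R^n,\ \sum_{i=1}^ns_iv_i=\bar x\Bigr\}.
\]
This is the restriction of a convex function of $\bar x\in\R^d$. For each $x$ we fix a minimiser $s(x)$. Start the Poisson dynamics from $\Lambda_{2N}$, which contains $\{F\le3N^3\}$. For a large constant $K=K(J)$ to be chosen, put
\[
  R(t)=2N^3-KNt\qquad(0\le t\le N^2/K).
\]
Let $\tau$ be the first time $t\le N^2/K$ at which some site $x$ with $F(x)\le R(t)$ is in state $0$, with $\tau=\infty$ if there is none. We shall prove
\begin{equation}\label{eq:barrier}
  \PP(\tau<\infty)\le e^{-cN^{1/3}}.
\end{equation}
Since $R(t)\ge N^3$, this gives the second inequality in Proposition~\ref{prop:main} after a change of $N$ by a constant factor.

If $\tau<\infty$, then at time $\tau$ some site $z$ with $F(z)\le R(\tau)$ flips from $1$ to $0$. We distinguish two cases according to the size of
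\[
  a(z)=\min_i|s_i(z)|.
\]
When $a(z)$ is small, the barrier is nearly parallel to a generator at $z$. Along that generator it then recedes faster than the zeros can advance. When $a(z)$ is large, the site $z$ is protected by a layer of ones whose dynamics is symmetric. The choice of a cubic function makes this layer thin enough to pay for the logarithm in its entropy.

\subsection{Sites near a flat direction}

\begin{lemma}\label{lem:flat}
If $K$ is large enough, then $\PP(\tau<\infty,\ a(z)\le\sqrt N)\le e^{-\sqrt N}$.
\end{lemma}

\begin{proof}
Label the generators so that $|s_1(z)|=a(z)$. Just before any site $x$ flips to $0$, zeros carry at least half of the weight at $x$. So either one of $x\pm g_1$ is a zero, or there is $i\ne1$ such that both $x+g_i$ and $x-g_i$ are zeros.

Let $k=\floor{\sqrt N}$. We construct sites $z_0=z,z_1,\ldots,z_k$, times $\tau=t_0>t_1>\cdots>t_k$, and vectors $s^0=s(z),s^1,\ldots,s^k$, such that $z_j$ flips to $0$ at time $t_j$ and $\sum_is^j_iv_i=\bar z_j$. Given $z_j$, choose a neighbour $z_{j+1}=z_j\pm g_i$ that is a zero just before $t_j$, and change the $i$th coordinate of $s^j$ by $\pm1$ accordingly. By the first paragraph, we can do this with $i=1$, or else with $|s^{j+1}_i|\le\max(|s^j_i|,1)$. Consequently, for all $j\le k$,
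\[
  F(z_j)\le\sum_i|s^j_i|^3\le F(z)+(2\sqrt N)^3+n\le R(\tau)+9N^{3/2}.
\]
The right side is less than $3N^3$. So $z_{j+1}$ was initially a one, and we may take $t_{j+1}$ to be the time of its last flip before $t_j$.

For $j\ge1$, the definition of $\tau$ gives $F(z_j)>R(t_j)$. Hence $KN(\tau-t_j)<9N^{3/2}$. We have found a chain of $k$ rings in $\Lambda_{2N}$ within a time interval of length $9\sqrt N/K$. As in~\eqref{eq:chains}, the probability that such a chain exists before time $N^2$ is at most
\[
  CN^{d+2}(2n+1)^k\bigl(9\sqrt N/K+1\bigr)^k/k!,
\]
which is at most $e^{-\sqrt N}$ for large $K$.
\end{proof}

\subsection{Sites away from the flat directions}

Fix a site $z$ with $F(z)\le2N^3$ and $a=a(z)>\sqrt N$, and write $s=s(z)$. Reorient and label the generators so that all $s_i$ are positive, $s_1=a$, and $v_2$ is not parallel to $v_1$. Note that $a\le N$ and $s_i\le2N$. Set
\[
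  M=7n,\qquad h=\frac{a^3}{2M},\qquad b_i=\floor{h/s_i^2},\qquad b=b_1.
\]
Then $b$ is of order $a$, and $b_i\le b$ and $M(b_i+1)\le s_i$ for every $i$. Define
\begin{align*}
  G&=\{x\in\Gamma:F(x)\le F(z)\},\\
  U&=\Bigl\{z+\sum_it_ig_i:\ t_i\in\Z,\ -M(b_i+1)\le t_i\le b_i\Bigr\},\qquad W=U\setminus G.
\end{align*}

\begin{lemma}[The protecting layer]\label{lem:layer}
\leavevmode
\begin{enumerate}
\item[(a)] Every $x\in U$ satisfies $F(x)\le F(z)+a^3/2$.
\item[(b)] If $y\in W$, then for each $i$ we have $y-g_i\in U$, and $y-m_ig_i\in G$ for some integer $m_i\ge1$.
\item[(c)] If $y\in W$ and $t_1,\ldots,t_n\ge0$ are integers, then $y+\sum_it_ig_i\notin G$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $U$ we have $F(z+\sum_it_ig_i)\le\sum_i(s_i+t_i)^3$, with all $s_i+t_i\ge0$. Each term exceeds $s_i^3$ by at most $7s_i^2b_i\le7h$. Since $7nh=a^3/2$, this proves (a).

For $0\le u\le s_i$ we have $s_i^3-(s_i-u)^3\ge us_i^2$. If some $t_i$ equals its lower limit $-M(b_i+1)$, the $i$th term therefore drops by at least $Mh=7nh$, and the site belongs to $G$. So a representation of $y\in W$ has no coordinate at its lower limit. Lowering $t_i$ by one, or all the way to that limit, gives (b).

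Finally, $\bar y$ is a convex combination of $\bar y+\sum_it_iv_i$ and the points $\bar y-m_iv_i$, with weights proportional to $1$ and $t_i/m_i$. As $y\notin G$, convexity of $F$ gives (c).
\end{proof}

Let $\omega$ be the process with $G$ frozen at $1$, the complement of $G\cup U$ frozen at $0$, and $W$ initially filled with ones. By Lemma~\ref{lem:layer}(b), its initial configuration is ordered on $W$. Lemma~\ref{lem:ordered} shows that $\omega$ is a symmetric chain on the set $\Omega_z$ of configurations that are ordered on $W$ and have these frozen values. Let $L$ be the number of cosets of $\Z g_1$, called \emph{lines}, that meet $U$.

\begin{lemma}[Activity, distance and entropy]\label{lem:count}
We have $L\ge\max(1,ca^3/N^2)$, and the following hold.
\begin{enumerate}
\item[(a)] The total jump rate of $\omega$ is always at most $L$.
\item[(b)] If $z+g_1$ is a zero of a configuration in $\Omega_z$, then $W$ contains at least $c_1bL$ zeros, where $c_1=c_1(J)>0$.
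\item[(c)] $\log|\Omega_z|\le CL\log(CN/a)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Varying $t_2$ shows that $L\ge b_2+1\ge\max(1,h/s_2^2)$, which is the first assertion.

(a) On each line, the sites of $G$ form an interval, by convexity. If $y\in W$ is a one, then $y-g_1$ is a one of $U$; repeating this leads to $G$ along a string of ones. So the ones on each line form an interval. By Lemma~\ref{lem:ordered}, only the last site of this interval and the site after it can flip, each at rate $1/2$.

(b) Let $U_+$ be the part of $U$ given by $1\le t_1\le b$ and $0\le t_i\le b_i$ for $i\ge2$. A zero $y$ in $U$ belongs to $W$, so every $y+g_i$ is also a zero. Starting from $z+g_1$, we see that all of $U_+$ consists of zeros of $W$. A bounded number of translates of $U_+$ cover $U$, and each line meeting $U$ contains at least $b$ of its sites. Hence $|U_+|\ge c|U|\ge cbL$.

(c) Consider a coset $P$ of $\Z g_1+\Z g_2$ that meets $U$, and identify it with $\Z^2$ with the product order. Let $L_P$ be the number of lines in $P$ that meet $U$. Then $L_P\ge b_2+1$ and $\sum_PL_P=L$. Since $U$ has diameter at most $Cb$, the set $P\cap U$ lies in a box of side $Cb$.

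Let $y\le y'$ be sites of $P\cap W$, and suppose that $y'$ is a one. A monotone lattice path from $y'$ down to $y$ avoids $G$, by Lemma~\ref{lem:layer}(c). By Lemma~\ref{lem:layer}(b) and the ordering, it consists of ones of $W$. The ones in $P\cap W$ are therefore determined by their maximal elements. These form an antichain in $\Z^2$, which is determined by its set of first coordinates and its set of second coordinates. The number of possibilities is at most
\[
  2^{L_P}\sum_{r\le L_P}\binom{Cb}{r}
  \le\Bigl(\frac{Cb}{L_P}\Bigr)^{L_P}
  \le\Bigl(\frac{Cb}{b_2+1}\Bigr)^{L_P}
  \le\Bigl(\frac{CN^2}{a^2}\Bigr)^{L_P},
\]
where we used $b/(b_2+1)\le s_2^2/a^2$. Multiplying over $P$ proves (c).
\end{proof}

\begin{lemma}[Lifetime of the layer]\label{lem:life}
If $K$ is large enough, the probability that $z+g_1$ is a zero of $\omega$ at some time up to $\theta=a^3/(KN)$ is at most $e^{-cN^{1/3}}$.
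\end{lemma}

\begin{proof}
Let $V(\sigma)$ be the number of zeros of $\sigma$ in $W$, and let $r(\sigma,\sigma')$ be the jump rates. Each jump changes $V$ by one. For $0<\lambda\le1$, put $u_t(\sigma)=e^{\lambda V(\sigma)}\PP(\omega_t=\sigma)$. Symmetry of the rates and Lemma~\ref{lem:count}(a) give
\[
  \frac{d}{dt}\|u_t\|_2^2
  =2\sum_{\sigma,\sigma'}r(\sigma,\sigma')\bigl[u_t(\sigma)u_t(\sigma')\cosh\lambda-u_t(\sigma)^2\bigr]
  \le2L\lambda^2\|u_t\|_2^2.
\]
Since $\|u_0\|_2=1$, we obtain $\EE e^{\lambda V(\omega_t)}\le|\Omega_z|^{1/2}e^{L\lambda^2t}$.

By Lemma~\ref{lem:count}(b), the event in the lemma requires a jump from a state with $V\ge c_1bL-1$. The expected number of such jumps up to time $\theta$ is at most
\[
  L\int_0^\theta\PP\bigl(V(\omega_t)\ge c_1bL-1\bigr)\,dt
  \le eL\theta\,|\Omega_z|^{1/2}\exp\bigl(L\lambda^2\theta-\lambda c_1bL\bigr).
\]
Take $\lambda=\min(1,c_1b/(2\theta))$. We have $b\ge c\sqrt N$ and $b^2/\theta\ge cKN/a$. By Lemma~\ref{lem:count}(c), the last bound is at most
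\[
  eL\theta\exp\Bigl\{L\Bigl[C\log\frac{CN}{a}-c\min\Bigl(\sqrt N,\frac{KN}{a}\Bigr)\Bigr]\Bigr\},
\]
where $c$ and $C$ do not depend on $K$. Recall that $1\le N/a<\sqrt N$. For $K$ large, and then $N$ large, the square bracket is at most $-cN/a$. Finally,
\[
  LN/a\ge c\max(N/a,\ a^2/N)\ge cN^{1/3},
\]
and $L\theta$ is bounded by a power of $N$.
\end{proof}

\begin{proof}[Proof of~\eqref{eq:barrier}]
By Lemma~\ref{lem:flat}, it remains to treat the event that $\tau<\infty$ and the flip at time $\tau$ occurs at a site $z$ with $a=a(z)>\sqrt N$. Use the notation above for this site, and put
\[
  t_0=\max\bigl(0,\floor{\tau-\theta/2}\bigr).
\]
As $\theta\ge\sqrt N/K$ is large, we have $0<\tau-t_0\le\theta$.

Since $F(z)\le R(\tau)$, all sites of $G$ are ones throughout $[0,\tau)$. All sites of $U$ are ones at time $t_0$. Indeed, if $t_0>0$, then $R(t_0)\ge R(\tau)+a^3/2$ and Lemma~\ref{lem:layer}(a) applies. If $t_0=0$, the same lemma gives $U\subset\{F\le3N^3\}$. So on $[t_0,\tau)$ the process dominates the copy of $\omega$ started at time $t_0$ and driven by the same clocks and coins.

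All sites $z-g_i$ belong to $G$, because $s_i\ge1$. For $z$ to flip at time $\tau$, every $z+g_i$ must therefore be a zero just before $\tau$. In particular, $z+g_1$ is a zero of that copy of $\omega$ within time $\theta$ of its start. For each fixed pair $(z,t_0)$, Lemma~\ref{lem:life} bounds the probability of this by $e^{-cN^{1/3}}$. There are $O(N^{d+2})$ such pairs, and a union bound completes the proof.
\end{proof}

\section{Extinction times, moments, and random errors}\label{sec:conseq}

\begin{proof}[Proof of Theorems~\ref{thm:plane} and~\ref{thm:all}]
The cube $Q_N$ contains a lattice translate of $cNZ\cap\Z^d$ and is contained in $CNZ$. By monotonicity, it suffices to prove the tail bounds for initial sets of the form $NZ\cap\Z^d$. For the Poisson schedule, they are Proposition~\ref{prop:main} with $\Gamma=\Z^d$. For the synchronous schedule, apply Proposition~\ref{prop:main} on the double cover. Then use the first inequality of Lemma~\ref{lem:compare} with $k$ a large multiple of $N^d$, and the second with $k$ a small multiple of $N^2$. This proves Theorem~\ref{thm:all} and the tail bounds in Theorem~\ref{thm:plane}.

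Now let $d=2$. The ones never leave the invariant region $CNZ$, and the upper tail bound holds when that whole region is initially filled. Restarting at multiples of $BN^2$ gives $\PP(T_N>jBN^2)\le e^{-cNj}$ for all $j\ge1$. Thus $\EE T_N^r=O(N^{2r})$. The lower tail bound gives $\EE T_N^r\ge\frac12(AN^2)^r$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:random}]
Let $r$ be the range of $J$, and set $\gamma=2d(d+1)^2$ and $M=2d+3$.

We first note that a set of ones covered by $M$ cubes of radius $2rt$ is extinct after $Ct^d$ rounds with probability at least $1-e^{-ct}$, for large $t$. Cover each cube by a translate of a dilate of $Z$. Whenever two of these regions are within distance $2r$, replace them by a single larger one containing both. After at most $M$ replacements, we have at most $M$ invariant regions of diameter at most $Ct$, at mutual distance greater than $2r$. They evolve separately, and Theorem~\ref{thm:all} applies to each.

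Take a large integer $t_0$ and put $t_{k+1}=t_k^{d+1}$. Let $q_k$ be the probability that the origin is a one at time $t_k$. We show by induction that $q_k\le t_k^{-\gamma}$. For $k=0$ this holds when $\varepsilon$ is small, since $q_0\le(2rt_0+1)^d\varepsilon$.

Assume the bound for $k$, and consider the ones at time $t_k$ within distance $rt_{k+2}$ of the origin. This ball has at most $Ct_k^{\gamma/2}$ sites. The states at time $t_k$ of sites at mutual distance greater than $2rt_k$ are independent. So the probability that the ball contains $M$ ones at such distances is at most $(Ct_k^{-\gamma/2})^M$. If it does not, its ones are covered by $M$ cubes of radius $2rt_k$. The process restarted from these ones alone is then extinct by time $t_k+Ct_k^d\le t_{k+1}$, except with probability $e^{-ct_k}$. It agrees with the original process at the origin until time $t_{k+2}$. Hence
\[
  \PP\bigl(\text{the origin is a one at some time in }[t_{k+1},t_{k+2}]\bigr)
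  \le(Ct_k^{-\gamma/2})^M+e^{-ct_k}\le t_{k+1}^{-\gamma},
\]
provided $t_0$ is large. This closes the induction. The bounds are summable, so the Borel--Cantelli lemma and translation invariance finish the proof.
\end{proof}

\section{Concluding remarks and open problems}\label{sec:remarks}

\begin{enumerate}
\item \emph{The assumptions on the rule.} Some restriction on $J$ is necessary. If a site also votes for itself, the finite set $\{\sum_it_iv_i:t_i\in\{0,1\}\}$ is never eroded, because each of its sites has a neighbour in the set from every pair $\pm v_i$. Without the symmetry $J(-v)=J(v)$ the lower bound can fail: Toom's north-east-centre rule erases a square in linear time.

\item \emph{The upper bound in higher dimensions.} We expect $T_N=O(N^2)$ for every rule and every $d\ge3$. The proof of Lemma~\ref{lem:eigen} uses the fact that a partially inserted column is described by a single index. In higher dimensions a partially inserted layer has an extended boundary, and our count of paths no longer applies.

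\item \emph{Scaling limits.} For a general planar rule, it remains open whether $T_N/N^2$ converges in probability, and whether the droplet follows an anisotropic curve-shortening flow as in~\cite{lst}.

\item \emph{The lower tail.} The exponent $1/3$ comes from the cubic barrier and is not expected to be optimal. For the square lattice, the probability of extinction before a small multiple of $N^2$ is at most $e^{-cN}$~\cite{cmst,yz}. It would be natural to prove the same for all planar rules.
\end{enumerate}

\end{document}
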